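\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Qa}{{\QQ^{\mathrm{alg}}}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\td}{\mathrm{trdeg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
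\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Andr\'e-Oort plus Bogomolov]{Andr\'e-Oort plus Bogomolov for the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Bogomolov form of the local Andr\'e-Oort conjecture for the universal abelian variety $\pi:\cX\to\cA_{g,1,n}$. Fix a prime $p$. We show that an irreducible subvariety of $\cX$ is special if, for every $\epsilon>0$, it contains a dense set of points which have N\'eron-Tate height at most $\epsilon$ and lie on canonical lifts at $p$. Nothing is assumed about the dimension or the Betti rank of the subvariety, or about the ramification of the points. When the generic abelian variety over its base is simple, $\epsilon$ may be multiplied by the Faltings height of the fibre. For arbitrary CM fibres we reach the same conclusion with $\epsilon\Delta^{-\delta}$ in place of $\epsilon$, where $\Delta$ is the discriminant of the fibre and $\delta>0$ is arbitrary. The proof studies the iterates of the lifted Frobenius in a difference field.
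\end{abstract}

\maketitle

\section{Introduction}

The Manin-Mumford conjecture has been extended in two well-known directions. In the Bogomolov conjecture, proved by Ullmo~\cite{Ullmo} and Zhang~\cite{Zhang}, the abelian variety is fixed and torsion points are replaced by points of small N\'eron-Tate height. In the Andr\'e-Oort conjecture for the universal abelian variety $\pi:\cX\to\cA$, the points remain torsion and the abelian variety runs through the CM fibres. Building on work of Moonen~\cite{Moonen}, Scanlon~\cite{Sc} proved the local form of the latter conjecture, in which the fibres are canonical lifts at a fixed prime. The general form follows from theorems of Tsimerman~\cite{Ts} and Gao~\cite{GaoAO}. We ask whether the two extensions can be made at once. Must a subvariety $Y\subseteq\cX$ with dense sets of arbitrarily small points on CM fibres be special?

Buium and Poonen~\cite{BP} proved a statement of this kind for curves in the product of a modular curve with a fixed elliptic curve. When the abelian variety moves, the main tool is the height inequality of Dimitrov, Gao and Habegger~\cite{DGH}. It requires $Y$ to be non-degenerate, which forces $\dim Y\le g$. The relative Bogomolov conjecture~\cite{DGH2}, known for products of elliptic curves~\cite{DM,Ku}, concerns $\dim Y<g$. Beyond this range $Y$ may well contain a dense set of torsion points, so that a proof has to use the complex multiplication. The uniform Bogomolov theorem of Gao, Ge and K\"uhne~\cite{GGK} does apply to every $Y$. It bounds the number of isolated small points on each fibre, but it allows every fibre to have some. Nor does the Zilber-Pink conjecture (see the recent announcement~\cite{OAI}) answer the question, since a small point need not lie in a proper algebraic subgroup of its fibre.

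We give a positive answer in Scanlon's local setting, for subvarieties of any dimension (Theorem~\ref{main}). One consequence of our results is the following. If $Y\subseteq\cX$ is closed and nowhere dense, then for all canonical lifts $\cX_t$ outside a nowhere dense closed subset of $\cA$, every point of $Y_t$ is either torsion of bounded order or has height at least a constant times the Faltings height of $\cX_t$ (Corollary~\ref{generic}). We also prove a version which is uniform in the degree of $Y$ (Theorem~\ref{uniform}). For arbitrary CM fibres we obtain a positive answer with a loss smaller than every power of the discriminant (Theorem~\ref{allCM}). We are not able to remove that loss.

The idea of the proof is to make $Y$ non-degenerate by taking fibre products along the Frobenius. Ordinary fibre powers serve this purpose in~\cite{GaoB,DGH,GGK}, but they are of use only when one fibre carries many small points. On a canonical lift, a single small point $x$ produces many. Conjugating $x$ by the Frobenius automorphism and pulling back along the lifted Frobenius isogeny gives a small point $Fx$ on the same fibre. We show that if a component of $x$ satisfies no linear difference equation in $F$, then the tuples of its iterates have too small a transcendence degree to be small, unless $Y$ is invariant under an abelian subscheme. If $x$ does satisfy such an equation, then a Frobenius endomorphism rotates the locus of these tuples, and this again forces invariance.

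The use of difference equations comes from~\cite{Sc}, and the second half of our argument is related to the criterion of Edixhoven and Yafaev~\cite{EY} for Hecke-stable varieties. Frobenius congruences were used to bound heights from below by Amoroso and Dvornicich~\cite{AD} and, on abelian varieties, by Baker and Silverman~\cite{BS}. Model theoretic limits have been applied to uniform Bogomolov statements in~\cite{Hu,LLY}.

\section{Preliminaries}

Fix integers $g\ge1$ and $n\ge3$ and a prime $p\nmid n$. Let $\pi:\cX\to\cA$ be the universal principally polarized abelian scheme of relative dimension $g$ with level $n$ structure, over $\ZZ[\frac1n]$. We write $\cX^k$ for its $k$-th fibre power over $\cA$. Subvarieties are closed and defined over $\Qa$ unless we say otherwise. We fix embeddings of $\Qa$ into $\CC$ and into $\QQ_p^{\mathrm{alg}}$, and an element $\sigma$ of the decomposition group at $p$ inducing the $p$-th power map on the residue field. The group $\Gal(\Qa/\QQ)$ carries its Haar probability measure.

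We write $\hh$ for the fibrewise N\'eron-Tate height on $\cX^k(\Qa)$ given by the polarization. For $t\in\cA(\Qa)$, let $h(t)$ be the maximum of $1$ and the stable Faltings height of $\cX_t$. If $h_\cX$ is the Weil height attached to an immersion of $\cX$ in a projective space, then
\begin{equation}\label{ST}
h_\cX(\xi)\le C\big(\hh(\xi)+h(\pi(\xi))\big)
\end{equation}
with $C$ independent of $\xi$. This follows from the Silverman-Tate theorem (Theorem A.1 of~\cite{DGH}) and the comparison of the Faltings height with a Weil height on $\cA$.

An isogeny between fibres has \emph{multiplier} $q$ if it pulls the polarization back to $q$ times the polarization. The triples $(t,t',\phi)$ with $\phi:\cX_t\to\cX_{t'}$ of multiplier $p$ form a variety $\cH$ over $\QQ$. Both of its projections to $\cA$ are finite and \'etale.

\begin{definition}
A point $t\in\cA(\Qa)$ is \emph{canonical} if it belongs to $\cA(W[\FF_p^{\mathrm{alg}}])$ and $\cX_t$ is the Serre-Tate canonical lift of an ordinary abelian variety. For $\epsilon\geq0$ we set
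$$\Sigma(\epsilon):=\{\xi\in\cX(\Qa)\mid \pi(\xi)\text{ is canonical and }\hh(\xi)\le\epsilon\}.$$
\end{definition}

Let $t$ be canonical. Then $t$ is a CM point, $\sigma t$ is canonical, and the Frobenius lifts to an isogeny $\psi_t:\cX_t\to\cX_{\sigma t}$ of multiplier $p$ (see the appendix of~\cite{Messing}). For $\xi\in\cX_t(\Qa)$ the points $\sigma\xi$ and $\psi_t\xi$ have the same reduction. Since reduction is injective on homomorphisms,
\begin{equation}\label{commute}
\alpha^\sigma\circ\psi_t=\psi_t\circ\alpha\qquad\text{for all }\alpha\in\End(\cX_t).
\end{equation}
If $r\geq 1$ and $\sigma^rt=t$, then $\varpi:=\psi_{\sigma^{r-1}t}\circ\cdots\circ\psi_t$ is an endomorphism of $\cX_t$ of multiplier $p^r$. We call it a \emph{Frobenius endomorphism}. The differential of each factor is divisible by $p$, so the eigenvalues $\mu_1,\ldots,\mu_g$ of $\varpi$ on the Lie algebra are $p$-adically divisible by $p^r$. The remaining roots $p^r/\mu_a$ of its characteristic polynomial are therefore $p$-adic units.

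\begin{lemma}\label{conjugates}
If $t$ is canonical, then $\tau t$ is canonical for all $\tau$ in a subset of $\Gal(\Qa/\QQ)$ of measure at least $1/(2g)!$.
\end{lemma}

\begin{proof}
Suppose that $\tau$ fixes the roots of the characteristic polynomial of $\varpi$. The CM abelian variety $\cX_{\tau t}$ has potentially good reduction. Its $p$-divisible group is the product of two groups of height $g$, with $\varpi^\tau$ invertible on the first and topologically nilpotent on the second. The eigenvalues of $\varpi^\tau$ on the Lie algebra are still the $\mu_a$, so the first group has dimension $0$ and the second has dimension $g$. Thus the $p$-divisible group is the product of an \'etale and a multiplicative group. This characterizes canonical lifts.
\end{proof}

\begin{definition}
An irreducible subvariety $Y\subseteq\cX$ is \emph{special} if $\pi Y$ is a special subvariety of $\cA$ and the components of the geometric generic fibre of $Y\to\pi Y$ are torsion cosets, that is, translates of abelian subvarieties by torsion points.
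\end{definition}

We shall use four known theorems. The first is the Andr\'e-Oort conjecture. It applies to $\cX^k$ as well, through the natural finite map to the universal abelian variety of dimension $gk$.

\begin{theorem}[\cite{Ts,GaoAO}]\label{AO}
An irreducible subvariety of $\cA$ with a dense set of CM points is special. So is an irreducible subvariety of $\cX$ with a dense set of torsion points on CM fibres.
\end{theorem}

For an irreducible subvariety $X$ of an abelian variety, let $X^\circ$ be the complement of the union of the positive dimensional cosets contained in $X$. It is open, and it is nonempty exactly when $X$ has finite stabilizer~\cite{Ka}. It varies constructibly with $X$ (Lemma 11 of~\cite{Hr}; see also Section 3 of~\cite{Sc}).

\begin{theorem}[Theorem 1.3 of~\cite{GGK}]\label{UB}
Given $g'$ and $d$ there are $c>0$ and $c'$ with the following property. If $X$ is an irreducible subvariety of degree at most $d$ of a polarized abelian variety of dimension at most $g'$ over $\Qa$, then $X^\circ$ has at most $c'$ points of N\'eron-Tate height at most $c$.
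\end{theorem}

In~\cite{GGK} it is assumed that $X-X$ generates the abelian variety. One reduces to that case by translating $X$ by one of its small points and dividing $c$ by $4$.

The third theorem combines Gao's criterion for non-degeneracy with the height inequality. Let $w$ be a point of an abelian variety $B$ over an algebraically closed extension of $\Qa$. For an abelian subvariety $N\le B$, let $\delta_w(N)$ be the least transcendence degree over $\Qa$ of a field of definition of the pair $(B/N,w+N)$. It is the dimension of the locus of this pair in a universal abelian variety, and it is unchanged by isogenies.

\begin{theorem}[Theorem 1.1 of~\cite{GaoB} and Theorem 1.6 of~\cite{DGH}]\label{HI}
Let $W\subseteq\cX$ be irreducible, with generic point $w$, and let $B$ be the fibre through $w$. Suppose that $w$ lies in no proper algebraic subgroup of $B$ and that $\dim N+\delta_w(N)\ge\dim W$ for every abelian subvariety $N\le B$. Then there are $c_1>0$ and $c_2$ such that $\hh(\xi)\ge c_1h(\pi(\xi))-c_2$ on a dense open subset of $W$.
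\end{theorem}

For the fourth, put $V:=(\QQ^{2g})^d$. Each component of $\cX^d(\CC)$ is the quotient of $V_\RR\times\fh_g$ by an arithmetic subgroup $\Gamma$ of $V\rtimes\mathrm{Sp}_{2g}$, where $\fh_g$ is the Siegel upper half space. Let $W\subseteq\cX^d$ be irreducible, let $\widetilde W$ be an analytic component of its preimage, and let $\Gamma_W$ be the stabilizer of $\widetilde W$ in $\Gamma$. The \emph{connected monodromy group} $M$ is the identity component of the Zariski closure of $\Gamma_W$. Put $V_M:=M\cap V$ and let $G$ be the image of $M$ in $\mathrm{Sp}_{2g}$. The following statement consists of Deligne's semisimplicity theorem and a form of Manin's theorem of the kernel.

\begin{theorem}[see~\cite{Andre}]\label{mono}
The group $G$ is semisimple. If $G$ acts trivially on $V_M$, then a nonzero multiple of the generic point of $W$ lies in an abelian subvariety of its fibre which is isotrivial, that is, isomorphic to an abelian variety defined over $\Qa$.
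\end{theorem}

Here is our main theorem.

\begin{theorem}\label{main}
Let $Y\subseteq\cX$ be an irreducible subvariety. If $Y\cap\Sigma(\epsilon)$ is Zariski dense in $Y$ for every $\epsilon>0$, then $Y$ is special.
\end{theorem}

After adding a level structure, we may apply it to the closure of the image of a section.

\begin{corollary}
Let $B\to S$ be a principally polarized abelian scheme over an irreducible variety over $\Qa$, with generically finite moduli map, and let $f$ be a section which is not torsion. There are $\epsilon>0$ and a dense open $U\subseteq S$ such that $\hh(f(t))>\epsilon$ whenever $t\in U(\Qa)$ and $B_t$ is a canonical lift at $p$.
\end{corollary}

\section{Proof of main theorem}

We begin with two lemmata on algebraic points. The first bounds the height of a point which often reduces to the origin. Its proof uses an interpolation determinant and a zero estimate in the manner of Masser and W\"ustholz~\cite{MW}. We allow an arbitrary prime for the sake of Section~\ref{sectionCM}.

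\begin{lemma}\label{det}
There is $c=c(g,n)>0$ with the following property. Let $\ell\nmid n$ be a prime, fix an embedding $\Qa\hookrightarrow\QQ_\ell^{\mathrm{alg}}$, and let $Q\in\cX_t(\Qa)$ be a point of infinite order. Suppose that, for all $\tau$ in a set of measure $\eta>0$, the point $\tau Q$ of $\cX$ is integral over an extension of $\QQ_\ell$ of ramification index at most $e$ and reduces to the origin of its fibre. Then
$$\hh(Q)\ge c\,e^{-2}\ell^{-4}\big(\eta/h(t)\big)^{4g+2}.$$
\end{lemma}

\begin{proof}
Normalize the valuation by $v(\ell)=1$. For $P$ in the kernel of reduction let $v(P)$ be the least valuation of its formal coordinates. Then $v(\ell P)\ge\min\{v(P)+1,\ell v(P)\}$. Multiplying $Q$ by a power of $\ell$ not exceeding $e\ell^2$, we may assume that $v(\tau Q)\ge2$ for all our $\tau$. It then suffices to show that $\hh(Q)\ge c(\eta/h(t))^{4g+2}$.

Fix a projective immersion of $\cX$ over $\ZZ[\frac1n]$, and immerse $\cX^2$ by the Segre map. Constants $C_1,C_2,C_3\geq 1$ will depend only on this choice. Let $L\ge2$ be an integer, put $P:=(Q,LQ)\in\cX_t^2$, and let $H$ be the Zariski closure of $\ZZ P$. The terms of degree $k$ in the exponential of a formal group have denominators dividing $k!$. Hence, after division by one of them which is a unit, the homogeneous coordinates of $m\,\tau P$ have the form
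\begin{equation}\label{series}
\sum_{k\ge0}a_km^k\qquad\text{with }v(a_k)\ge k.
\end{equation}
A form which vanishes at infinitely many $mP$ therefore vanishes at all of them. So every infinite subgroup of $\ZZ P$ is dense in $H$, and $H$ is connected. Either $\dim H\ge2$, or $H$ is a curve of degree at least $L^2$. A general projection to the plane shows that there are $R:=(L+1)(L+2)/2$ monomials of degree $L$ which are linearly independent on $H$.

Let $D$ be the divisor cut on $\cX_t^2$ by a form of degree $L$. Its translates are numerically equivalent to it. By B\'ezout's theorem, any intersection of translates of $D$ has at most $J:=C_1L^{2g}$ components, for a suitable integer $C_1$. We claim that if $mP\in D$ for $0\le m\le 2gJ$, then $H\subseteq D$. Put $Z_j:=\bigcap_{a=0}^j(D-aP)$. Let $d_j$ be the largest dimension of a component of $Z_j$ containing some $mP$ with $0\le m\le 2gJ-j$. These numbers are nonincreasing and lie between $0$ and $2g-1$, so $d_j=d_{j+J}$ for some $j$. Let $Z$ be a component of $Z_{j+J}$ realizing $d_{j+J}$. Then $Z,Z+P,\ldots,Z+JP$ are components of $Z_j$, and two of them coincide. So $Z$ is stable under $H$. As $Z$ meets $H$, we get $H\subseteq Z\subseteq D$.

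By the claim, our $R$ monomials have a nonzero determinant at some $R$ of the points $mP$ with $0\le m\le2gJ$. The monomials also have the form~\eqref{series}. So, in the normalized coordinates, the conjugate of this determinant by any of our $\tau$ has valuation at least $R(R-1)/2$. The product formula and~\eqref{ST} give
$$\eta\,\frac{R(R-1)}2\log\ell\le C_2RL\big(h(t)+L^{4g+2}\hh(Q)\big)+\log R!.$$
Thus $\eta L\le C_3\big(h(t)+L^{4g+2}\hh(Q)\big)$. Taking $L:=\lceil 2C_3h(t)/\eta\rceil$ gives $\hh(Q)\ge L^{-4g-2}$.
\end{proof}

The Frobenius congruence supplies points to which Lemma~\ref{det} applies.

\begin{lemma}\label{congruence}
Let $t$ be canonical, let $B\le\cX_t^k$ be an abelian subvariety, and let $\zeta\in B(\Qa)$ have infinite order and degree at most $D$ over $\QQ(t)$. There is $Q\in B(\Qa)$ of infinite order with $\hh(Q)\le4p^2\hh(\zeta)$ and with the following property. For all $\tau$ in a set of measure at least $c(g,n)\,p^{-4g^2}D^{-1}$, the point $\tau t$ is canonical, and $\tau Q$ has ramification index at most $D^2$ and reduces to the origin.
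\end{lemma}

\begin{proof}
For an isogeny $\phi$ of multiplier $p$ write $\phi^\vee:=p\phi^{-1}$. When $\tau t$ is canonical, define $Q_\tau$ by
$$\tau Q_\tau:=\psi_{\tau t}^\vee(\sigma\tau\zeta)-p\,\tau\zeta.$$
The right-hand side reduces to the origin and has ramification index at most $D^2$. It lies in $B^\tau$ by~\eqref{commute}, since $B^\tau$ is the image of an endomorphism of $\cX_{\tau t}^k$. So $Q_\tau\in B$.

We have $Q_\tau=\phi^\vee\zeta'-p\zeta$, where $(t,t',\phi)\in\cH$ and $\zeta'$ is a Galois conjugate of $\zeta$ lying over $t'$. The pair $(t',\phi)$ is determined by a subgroup of $\cX_t[p]$ and a level structure, so there are at most $(pn)^{4g^2}$ possibilities for it. For each of them there are at most $D$ possibilities for $\zeta'$. By Lemma~\ref{conjugates}, $Q_\tau$ takes some value $Q$ on a set of the asserted measure. The two terms of $Q$ have heights $p\hh(\zeta)$ and $p^2\hh(\zeta)$. These differ, so $Q$ has infinite order, and $\hh(Q)\le4p^2\hh(\zeta)$.
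\end{proof}

We now pass to a difference field. Fix a nonprincipal ultrafilter on $\NN$. Limits and the words ``almost all'' refer to it. Let $\Omega$ be the ultrapower of $\Qa$, with $\sigma$ acting coordinatewise. We write $z=[z_i]$ for the $\Omega$-point of a variety given by a sequence of algebraic points.

For the rest of this section, $s=[s_i]\in\cA(\Omega)$ is given by a sequence of canonical points. Put $A:=\cX_s$, and let $K$ be the algebraic closure of $\Qa(s)$ in $\Omega$. All abelian subvarieties and endomorphisms of the powers of $A$ are defined over $K$. For $z\in A^k(\Omega)$ let $X(z)\subseteq A^k$ be the locus of $z$ over $K$. It is irreducible, of dimension $\td(z/K)$.

A variety or morphism over $K$ is defined over a finite extension of $\QQ(s)$. For almost all $i$ it therefore has a specialization, which we mark with the index $i$, defined over an extension of $\QQ(s_i)$ of bounded degree. Constructible properties pass to almost all specializations. We call $z\in A^k(\Omega)$ \emph{small} if $\hh(z_i)\to0$. Homomorphisms preserve smallness. Note that $z$ may have infinite order even though every $z_i$ is torsion.

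\begin{lemma}\label{degree}
Let $y\in A^k(\Omega)$ be small and of infinite order, and suppose that $X(y)$ has finite stabilizer. Then there is $D$ such that, for almost all $i$, the point $y_i$ has infinite order and degree at most $D$ over $\QQ(s_i)$.
\end{lemma}

\begin{proof}
If almost all $y_i$ were torsion, Theorem~\ref{AO} would apply to the locus of $y$ over $\Qa$. Then $X(y)$ would be a torsion coset with finite stabilizer, and $y$ would be torsion.

Write $X:=X(y)$. The nonempty open set $X^\circ$ is defined over $K$, so it contains $y$. Hence $y_i\in X_i^\circ$ for almost all $i$. The conjugates of $y_i$ over a field of definition of $s_i$ and $X_i$ also lie in $X_i^\circ$, and they have the same height as $y_i$. By Theorem~\ref{UB} their number is bounded.
\end{proof}

These lemmata settle the case of bounded Faltings height.

\begin{proposition}\label{bounded}
Let $B\le A^k$ be an abelian subvariety such that the Faltings height of $B_i$ is bounded for almost all $i$. If $y\in B(\Omega)$ is small, then $X(y)$ is a torsion coset.
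\end{proposition}

\begin{proof}
Apply an endomorphism of $B$ whose kernel has the same identity component as the stabilizer of $X(y)$. We may then assume that this stabilizer is finite, and we must show that $y$ is torsion. Suppose that it is not. By Lemma~\ref{degree}, we may apply Lemma~\ref{congruence} to almost all $y_i$ with a fixed $D$. We obtain points $Q_i\in B_i$ of infinite order with $\hh(Q_i)\to0$.

Choose over $K$ an isogeny $\rho$ from $B$ to a principally polarized abelian variety $B'$ with level $n$ structure. The Faltings heights of the $B_i'$ are bounded, and $B_i'$ and $\rho_i$ are defined over extensions of $\QQ(s_i)$ of bounded degree. When $\tau s_i$ is canonical, the conjugate of $B_i'$ by $\tau$ has good reduction, and the conjugate of $\rho_i$ respects the kernels of reduction. So the points $\rho_iQ_i$ satisfy the hypotheses of Lemma~\ref{det}, in dimension $\dim B$, with $\ell=p$ and with fixed $e$ and $\eta$. Their heights are therefore bounded away from zero, a contradiction.
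\end{proof}

From this we deduce the relative Bogomolov conjecture for points on canonical lifts.

\begin{proposition}\label{relative}
Let $B\le A^k$ be an abelian subvariety and let $y\in B(\Omega)$ be a small point lying in no proper algebraic subgroup of $B$. Then
$$\td(y/K)\ge\dim B-\td(K/\Qa).$$
\end{proposition}

\begin{proof}
Otherwise $\delta_y(0)<\dim B$. Choose $N\le B$ minimizing $\dim N+\delta_y(N)$. Then
\begin{equation}\label{deficit}
\delta_y(N)<\dim B/N.
\end{equation}
Replace $B/N$ by an isogenous principally polarized abelian variety with level structure. Let $W$ be the locus over $\Qa$ of the image of $y$ in the corresponding universal abelian variety, so that $\dim W=\delta_y(N)$. For $N\le N'\le B$, minimality gives $\dim N'/N+\delta_y(N')\ge\dim W$. Thus Theorem~\ref{HI} applies to $W$. Since $y$ is small, the Faltings heights of almost all $B_i/N_i$ are bounded.

Let $B''$ be a complement of $N$ in $B$ up to isogeny, and let $y''$ be the image of $y$ under an isogeny $B/N\to B''$. By Proposition~\ref{bounded}, $X(y'')$ is a torsion coset. As $y''$ lies in no proper algebraic subgroup, $X(y'')=B''$. But $\dim X(y'')\le\delta_y(N)$, contrary to~\eqref{deficit}.
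\end{proof}

The loss $\td(K/\Qa)$ in this inequality does not depend on $k$. We shall make it negligible by iterating the Frobenius.

The points $(s_i,\sigma s_i,\psi_{s_i})$ of $\cH$ define an isogeny $\psi:A\to\cX_{\sigma s}$. Since $\cH$ is finite over $\cA$ on both sides, $\psi$ is defined over $K$ and $\sigma(K)=K$. On the vector space $A(\Omega)\otimes\QQ=A(\Omega)/\text{torsion}$ we have the automorphism
$$F:=\psi^{-1}\circ\sigma.$$
By~\eqref{commute} it commutes with $E:=\End(A)\otimes\QQ$. The smallness of $z$, the finiteness of the stabilizer of $X(z)$, and the field $K(z)^{\mathrm{alg}}$ depend only on the line spanned by $z$ in this vector space. The operator $F$ preserves the first two properties, and $K(Fz)^{\mathrm{alg}}=\sigma(K(z)^{\mathrm{alg}})$. We say that $z$ is \emph{$F$-finite} if $\QQ[F]z$ is finite dimensional.

\begin{lemma}\label{finite}
If $x\in A(\Omega)$ is small and $X(x)$ has finite stabilizer, then $x$ is $F$-finite.
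\end{lemma}

\begin{proof}
The $\alpha\in E$ for which $\alpha x$ is $F$-finite form a left ideal. As $E$ is semisimple, this ideal is $Ee$ for an idempotent $e$. Put $u:=ex$ and $v:=(1-e)x$, and let $B\le A$ be the image of $1-e$. Replacing $x$ by a multiple, we may regard $x=u+v$ as an equation in $A(\Omega)$, with $v\in B(\Omega)$. It suffices to show that $B=0$.

The quotient of $E[F]x$ by its $F$-finite elements is a finitely generated torsion-free $\QQ[F]$-module, so it is free. The map $\alpha\mapsto\alpha v$ embeds $E(1-e)$ in this quotient as a finite dimensional subspace $U$. Choose a basis of the free module, and an integer $m\geq 1$ larger than the degrees of all coordinates of elements of $U$. Then the sum of the spaces $F^{mj}U$, for $j\ge0$, is direct. Since $\mathrm{Hom}(B,A)\otimes\QQ=E(1-e)$, it follows that for every $k$ the small point
$$y:=(v,F^mv,\ldots,F^{m(k-1)}v)$$
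lies in no proper algebraic subgroup of $B^k$. Proposition~\ref{relative} gives
$$\td(y/K)\ge k\dim B-\td(K/\Qa).$$

On the other hand, $u$ is $F$-finite, so all the $F^ju$ with $j\geq0$ together have finite transcendence degree $C$ over $K$. Applying $\sigma^j$ shows that $\td(F^jv/K(F^ju))=\td(v/K(u))$. Hence
$$\td(y/K)\le C+k\,\td(v/K(u)).$$
Letting $k$ grow, we find that $v$ is a generic point of $B$ over $K(u)$. So $X(x)$ is stable under $B$, and $B=0$.
\end{proof}

It remains to understand the solutions of linear difference equations in $F$. Heights play no part in the next lemma.

\begin{lemma}\label{rotation}
If $x\in A(\Omega)$ is $F$-finite and $X(x)$ has finite stabilizer, then a nonzero multiple of $x$ lies in an isotrivial abelian subvariety of $A$.
\end{lemma}

\begin{proof}
We may assume that $d:=\dim\QQ[F]x$ is positive. Let $w\in A^d(\Omega)$ represent a suitable nonzero multiple of $(x,Fx,\ldots,F^{d-1}x)$. Then
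$$c\,\sigma w=\psi(Cw)$$
for a positive integer $c$ and a nonsingular integer matrix $C$. Let $W\subseteq\cX^d$ be the locus of $w$ over $\Qa$. We use the notation of Theorem~\ref{mono} and put $\fg:=\mathrm{Lie}\,G(\RR)$. The proof has three steps.

\medskip
\noindent{\bf Step 1}: \emph{A Frobenius endomorphism gives a symmetry of $\widetilde W$.}

Let $\cT$ be the variety of triples $(\xi,\xi',\phi)$, with $\xi,\xi'\in\cX^d$ and $(\pi\xi,\pi\xi',\phi)\in\cH$, such that $c\,\xi'=\phi(C\xi)$. It is defined over $\QQ$, and both its projections to $\cX^d$ are finite and \'etale. The locus $T\subseteq\cT$ of $(w,\sigma w,\psi)$ over $\Qa$ maps onto $W$ and onto $W^\sigma$. Fix an index $i$ such that $(w_i,\sigma w_i,\psi_{s_i})\in T$ and $w_i$ is a smooth point of $W$. At this triple, the germ of $T$ is contained in the preimages of $W$ and of $W^\sigma$. Both preimages are smooth there of dimension $\dim T$, so the three germs agree. Thus $\cT$ gives an isomorphism of complex germs $(\cX^d,w_i)\to(\cX^d,\sigma w_i)$ taking $W$ to $W^\sigma$.

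The same reasoning applies to the conjugates of these algebraic data by each $\sigma^j$. Choose $r\geq1$ such that $\sigma^r$ fixes $w_i$ and $W$, and compose the first $r$ isomorphisms. We obtain an automorphism of the germ $(\cX^d,w_i)$ preserving $W$. Let $(b,\omega)\in\widetilde W$ lie over $w_i$. Let $\gamma\in\mathrm{GSp}_{2g}(\QQ)$ represent the Frobenius endomorphism $\varpi$ of $\cX_{s_i}$ of multiplier $p^r$, so that $\gamma\omega=\omega$. Our automorphism lifts to
$$\theta(b',\omega'):=\big(b+(\gamma\otimes c^{-r}C^r)(b'-b),\ \gamma\omega'\big).$$
This formula defines an automorphism of all of $V_\RR\times\fh_g$. Its translation part is rational, because $c^rw_i=\varpi(C^rw_i)$. So $\theta$ normalizes $V\rtimes\mathrm{Sp}_{2g}$ and commensurates $\Gamma$. It preserves a germ of the irreducible analytic set $\widetilde W$, so $\theta\widetilde W=\widetilde W$. Hence $\theta$ commensurates $\Gamma_W$ and normalizes $M$, and $\gamma$ normalizes $G$.

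Put $\Gamma':=\Gamma_W\cap M(\RR)^0$, which is Zariski dense in $M$. Let $\Lambda$ be the closure in $M(\RR)^0$ of the group generated by the $\theta^j\Gamma'\theta^{-j}$ for $j\in\ZZ$. Then $\Lambda$ preserves $\widetilde W$.

\medskip
\noindent{\bf Step 2}: \emph{The image of $\Lambda$ in $G(\RR)^0$ is dense.}

Let $\overline\Lambda$ be the closure of this image. Its Lie algebra $\overline\fl$ is normalized by $\Gamma'$, so it is an ideal of $\fg$. The element $p^{-r/2}\gamma$ of $\mathrm{Sp}_{2g}(\RR)$ fixes $\omega$, so the closed group $\Theta$ which it generates is compact. This group normalizes $\overline\Lambda$. For $a\in\Theta^0$ and $\beta$ in the image of $\Gamma'$, the commutator $a\beta a^{-1}\beta^{-1}$ lies in $\overline\Lambda{}^0$ by connectedness. So the automorphism of $\fg/\overline\fl$ induced by $a$ commutes with the adjoint action of $\Gamma'$, hence with that of $G$. As $\fg/\overline\fl$ is semisimple, this automorphism is trivial.

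Consequently some $\gamma^k$ with $k\ge1$ acts trivially on the ideal of $\fg$ complementary to $\overline\fl$. Suppose that this ideal is nonzero. The fixed space of $\gamma^k$ is defined over $\QQ$, so $\gamma^k$ centralizes a whole $\QQ$-simple factor $G_1$ of $G$. The group $G_1(\RR)$ is not compact, because $G$ has a Zariski dense group of integral points. Therefore $G_1(\RR)^0\omega$ has positive dimension, and $\gamma^k$ fixes it pointwise. But the tangent space of $\fh_g$ at $\omega$ is the symmetric square of the Lie algebra of $\cX_{s_i}$, and $\gamma$ acts on it with eigenvalues $\mu_a\mu_{a'}/p^r$. These have positive $p$-adic valuation, so none is a root of unity. This contradiction shows that $\overline\fl=\fg$.

\medskip
\noindent{\bf Step 3}: \emph{The group $G$ acts trivially on $V_M$.}

The Lie algebra $\fl$ of $\Lambda$ is an ideal of $\mathrm{Lie}\,M(\RR)$. Let $\fg'$ be its image in $\fg$. We recall Auslander's theorem (Theorem 8.24 of~\cite{Ra}): if a discrete subgroup of a Lie group is projected modulo a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. Apply this to the discrete subgroup $\Lambda/\Lambda^0$ of $M(\RR)^0/\Lambda^0$ and to the image of $V_M(\RR)$. That image is closed, since connected normal subgroups of $G(\RR)^0$ are closed. By Step 2, the semisimple algebra $\fg/\fg'$ is solvable. So $\fg'=\fg$, and $\fl$ contains $V':=[\fg,V_M(\RR)]$.

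Thus $\widetilde W$ is stable under translation by $V'$. Suppose that $V'$ has a nonzero projection to the $j$-th factor of $(\RR^{2g})^d$, and let $W_j\subseteq\cX$ be the $j$-th projection of $W$. Every point of a fibre of $W_j$ then lies on a translate of a nontrivial real one-parameter subgroup contained in that fibre. Its Zariski closure is a coset of positive dimension. Applying this to a complex point of the base which is generic over $\Qa$, we see that $X(F^{j-1}x)^\circ$ is empty. So $X(F^{j-1}x)$ has infinite stabilizer, and so does $X(x)$. This is contrary to our hypothesis. Hence $V'=0$.

\medskip
The lemma now follows from Theorem~\ref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $Y$ has only countably many proper subvarieties over $\Qa$, we may choose $\xi_i\in Y\cap\Sigma(1/i)$ so that each of them contains only finitely many terms of the sequence. Put $x:=[\xi_i]$ and $s:=\pi(x)$. Then $x$ is small, and it is a generic point of $Y$ over $\Qa$. The components of the geometric generic fibre of $Y\to\pi Y$ are the conjugates of $X(x)$. The base $\pi Y$ is special by Theorem~\ref{AO}.

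Let $N$ be the identity component of the stabilizer of $X(x)$, and let $\alpha$ be an endomorphism of $A$ whose kernel has identity component $N$. Then $\alpha x$ is small and $X(\alpha x)$ has finite stabilizer. By Lemmata~\ref{finite} and~\ref{rotation}, a nonzero multiple of $\alpha x$ lies in an isotrivial abelian subvariety. Almost all specializations of that subvariety have the same Faltings height. By Proposition~\ref{bounded}, $\alpha x$ is torsion. So $X(x)$ is a torsion translate of $N$, and $Y$ is special.
\end{proof}

\section{Refinements of the method}

We refine Theorem~\ref{main} in three ways. We let the bound on the height grow with the fibre, we consider CM fibres which are not canonical at a fixed prime, and we make the constants uniform in $Y$.

\subsection{Growth with the Faltings height}

\begin{theorem}\label{growth}
Let $Y\subseteq\cX$ be irreducible, and suppose that the geometric generic fibre of $\cX$ over $\pi Y$ is isogenous to a power of a simple abelian variety. Suppose that for every $\epsilon>0$ the points $\xi\in Y$ with $\pi(\xi)$ canonical and $\hh(\xi)\le\epsilon\,h(\pi(\xi))$ are Zariski dense in $Y$. Then $Y$ is special.
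\end{theorem}

\begin{proof}
Choose $x=[\xi_i]$ as before, now with $\hh(\xi_i)/h(s_i)\to0$. If $h(s_i)$ has a finite limit, then $x$ is small and the proof of Theorem~\ref{main} applies. Otherwise, redefine $z$ to be small if $\hh(z_i)/h(s_i)\to0$.

Proposition~\ref{relative} remains true. Indeed, in its proof $B/N$ is nonzero by~\eqref{deficit}, so it is isogenous to a positive power of the simple factor of $A$. The Faltings height of $B_i/N_i$ is therefore at least $h(s_i)/g-O(1)$, and Theorem~\ref{HI} already contradicts the smallness of $y$. The proofs of Lemmata~\ref{finite} and~\ref{rotation} are unchanged. Finally, $A$ has no nonzero isotrivial abelian subvariety, because $h(s_i)\to\infty$. So the point $\alpha x$ in the proof of Theorem~\ref{main} is torsion.
\end{proof}

\begin{remark}
Some hypothesis on the generic fibre is needed. On a product of two families, one could make $h(\pi(\xi))$ large by moving in the second factor alone.
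\end{remark}

\begin{corollary}\label{generic}
Let $Y\subseteq\cX$ be closed and nowhere dense. There are $\epsilon>0$, an integer $m\ge1$ and a dense open $U\subseteq\cA$ such that, for every canonical $t\in U$ and every $\xi\in Y_t(\Qa)$, either $m\xi=0$ or $\hh(\xi)>\epsilon\,h(t)$.
\end{corollary}

\begin{proof}
Consider the Zariski closure of the set of $\xi\in Y$ with $\pi(\xi)$ canonical and $\hh(\xi)\le\epsilon h(\pi(\xi))$. By Noetherianity it is independent of $\epsilon$ once $\epsilon$ is small. Each of its components which dominates a component of $\cA$ is special by Theorem~\ref{growth}. As the generic abelian variety is simple and $Y$ is nowhere dense, such a component is a torsion multisection. Let $U$ be the complement of the images of the other components.
\end{proof}

\subsection{Arbitrary CM fibres}\label{sectionCM}

For a CM point $t\in\cA(\Qa)$, let $\Delta(t)$ be the maximum of $3$ and the absolute value of the discriminant of the centre of $\End(\cX_t)$.

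\begin{theorem}\label{allCM}
There is $\kappa=\kappa(g)$ with the following property. Let $Y\subseteq\cX$ be irreducible. Suppose that for every $\epsilon>0$ the points $\xi\in Y$ such that $t=\pi(\xi)$ is a CM point and
$$\hh(\xi)\le\epsilon\,\big(h(t)\log\Delta(t)\big)^{-\kappa}$$
are Zariski dense in $Y$. Then $Y$ is special. For each $\delta>0$, the same is true with the bound $\hh(\xi)\le\epsilon\,\Delta(t)^{-\delta}$.
\end{theorem}

\begin{proof}
Let $t$ be a CM point. Let $\ell$ be the least prime dividing neither $n$ nor the discriminant of the centre of $\End(\cX_t)$, so that $\ell\ll\log\Delta(t)$. Put $q:=\ell^{(2g)!}$. Fix a place of $\Qa$ above $\ell$ and a lift $\sigma_q$ of the $q$-th power Frobenius there. The centre is maximal and unramified at $\ell$, and both $\sigma_q$ and the inertia group fix the normal closures of its CM fields.

We apply the main theorem of complex multiplication~\cite{Sh}. The id\`eles attached to inertia elements and to $\sigma_q$ are supported above $\ell$. Their reflex norms act on the $\ell$-adic Tate module by automorphisms and by an endomorphism, respectively. It follows that $t$ is integral and unramified at our place, and that the $q$-th power Frobenius lifts to an isogeny $\cX_t\to\cX_{\sigma_qt}$ of multiplier $q$. The same holds for every conjugate of $t$. The proof of Lemma~\ref{congruence} therefore applies with $\sigma_q$ and $q$ in place of $\sigma$ and $p$, all $\tau$ being allowed. Combining it with Lemma~\ref{det}, we find that any $\zeta\in\cX_t(\Qa)$ of infinite order and of degree at most $D$ over $\QQ(t)$ satisfies
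\begin{equation}\label{lower}
\hh(\zeta)\gg q^{-2}\ell^{-4}\big(q^{4g^2}h(t)\big)^{-4g-2}\gg\big(h(t)\log\Delta(t)\big)^{-\kappa}.
\end{equation}
Here $\kappa$ depends only on $g$, and the implied constants only on $g$, $n$ and $D$.

Now choose a generic sequence $\xi_i$ in $Y$ satisfying the first bound of the theorem with $\epsilon=1/i$. Define $x$ and $\alpha$ as in the proof of Theorem~\ref{main}. The proof of Lemma~\ref{degree} used only that the $s_i$ are CM points. So if $\alpha x$ had infinite order, then~\eqref{lower} would apply to almost all $\alpha_i\xi_i$ with a fixed $D$, contrary to the choice of the $\xi_i$. Hence $\alpha x$ is torsion and $Y$ is special.

The last assertion follows because $h(t)\ll_{\delta'}\Delta(t)^{\delta'}$ for every $\delta'>0$. For maximal orders this is a consequence of the averaged Colmez formula (Section 3 of~\cite{Ts}). Passing to a maximal order by an isogeny changes the Faltings height by $O(\log\Delta(t))$.
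\end{proof}

\subsection{Bounds}

As in~\cite{ScAU}, a theorem which holds in all Cartesian powers is automatically uniform. We use weakly special subvarieties in the sense of Pink~\cite{Pink}. Points are weakly special. If $Z$ is a special subvariety of a Cartesian power $\cX\times\cdots\times\cX$, then so are the components of the subvarieties of $\cX$ obtained from $Z$ by fixing all coordinates but the last.

\begin{theorem}\label{uniform}
Fix a projective immersion of $\cX$. For every $d$ there are $\epsilon>0$ and $m$ with the following property. If $Y\subseteq\cX_\CC$ is an irreducible subvariety of degree at most $d$, then $Y\cap\Sigma(\epsilon)$ is covered by at most $m$ weakly special subvarieties contained in $Y$.
\end{theorem}

\begin{proof}
By B\'ezout's theorem and induction on dimension, it suffices to find $\epsilon$ and $d'$ such that, if $Y$ is not weakly special, then $Y\cap\Sigma(\epsilon)$ lies on a hypersurface of degree at most $d'$ not containing $Y$. Suppose that $Y_i$ is a counterexample for $\epsilon=1/i$ and $d'=i$. The $Y_i$ define an irreducible variety $Y^*$ over the ultrapower of $\CC$, with a finitely generated field of definition $K_0$. The ultraproduct of the sets $Y_i\cap\Sigma(1/i)$ is Zariski dense in $Y^*$. By $\aleph_1$-saturation it contains points $x^{(1)},x^{(2)},\ldots$ which are independent generic points of $Y^*$ over $K_0\Qa$.

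The first $k$ of these points have transcendence degree at most $k\dim Y^*+\td(K_0/\QQ)$ over $\Qa$. So for some $k$, the point $x^{(k+1)}$ has transcendence degree exactly $\dim Y^*$ over $\Qa(x^{(1)},\ldots,x^{(k)})$. Let $Z$ be the locus of $(x^{(1)},\ldots,x^{(k+1)})$ over $\Qa$. Then $Y^*$ is a component of the fibre of $Z$ over $(x^{(1)},\ldots,x^{(k)})$. A product of canonical lifts is a canonical lift, so Theorem~\ref{main} in dimension $(k+1)g$ shows that $Z$ is special. Almost every $Y_i$ is a component of a fibre of $Z$, and so is weakly special. This is a contradiction.
\end{proof}

We expect that the loss in Theorem~\ref{allCM} is unnecessary.

\begin{conj}
Let $Y\subseteq\cX$ be irreducible. If for every $\epsilon>0$ the points of $Y$ on CM fibres with $\hh\le\epsilon$ are Zariski dense, then $Y$ is special.
\end{conj}

By Theorem~\ref{main}, along a generic sequence violating this conjecture the least prime at which the fibre is a canonical lift would tend to infinity. The Frobenius isogenies would then have unbounded degree, and the operator $F$ would not be available.

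\end{document}
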